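# Testing tensor rank in any number of dimensions

Claude

*Autonomous unpublished manuscript*

## Abstract

Low rank of a matrix can be tested by reading a number of entries that does not depend on the size of the matrix. For tensors, the known tests concern rank one. We show that over every field, the property of having tensor rank at most $r$ is testable with $\mathrm{poly}(r/\varepsilon)$ non-adaptive queries and one-sided error. The bound depends neither on the side lengths of the tensor nor on its order, and distance may be measured under any product distribution. For the usual (CP) notion of rank, this answers a question of Jin, Kwan, Sauermann and Wang.

The tester rests on a local-to-global theorem: if a tensor is close to rank $r$ after its coordinates are randomly merged into polynomially many blocks, then it was close to rank $r$ before merging. The main tool is a separation lemma. It says that when a sum of rank one tensors vanishes almost everywhere, the cancellation takes place within groups of similar terms.

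## 1 Introduction

Low rank is one of the basic ways in which a large array can be simple. This paper asks whether it can be recognized from a few entries when the array has many dimensions.

A *tensor* of order $n$ over a field $\mathbb F$ is a function $f\colon X\to\mathbb F$ on a product $X=X_1\times\dots\times X_n$ of finite sets. Its *rank* is the least $r$ for which
$$f(x)=\sum_{j=1}^r\prod_{i=1}^n u_{j,i}(x_i).$$
Fix a product distribution $\mu$ on $X$, and let $\operatorname{dist}(f,g)=\Pr_{x\sim\mu}[f(x)\ne g(x)]$. We write $\Delta(f)$ for the distance from $f$ to the nearest tensor of rank at most $r$. A *one-sided tester* always accepts tensors of rank at most $r$, and rejects with probability at least $2/3$ when $\Delta(f)\ge\varepsilon$.

**Example: matrices.** For $n=2$, Krauthgamer and Sasson [KS03] gave a tester with $O(r^2/\varepsilon^2)$ queries. Balcan, Li, Woodruff and Zhang [BLWZ19] improved this to $\tilde O(r^2/\varepsilon)$, which is nearly optimal for non-adaptive testers.

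**Example: direct sums.** A rank one tensor without zero entries is a direct sum over the group $\mathbb F^*$. Following David et al. [DDGKS17], Dinur and Golubev [DG19] gave a four-query test for $\pm1$ tensors whose soundness does not depend on $n$ or on the sets $X_i$. Bogdanov and Prakriya [BP21] obtained the same for all abelian groups.

Jin, Kwan, Sauermann and Wang [JKSW25] proved a testing theorem for partition rank one. They raised the problem of going beyond rank one, for partition rank or for other notions of tensor rank. We solve this problem for the rank defined above, in a form that extends both examples.

### Our Results

**Theorem 1.1 (rank is testable).** *For every field, every $r\ge1$ and every $\varepsilon\in(0,1)$, rank at most $r$ has a non-adaptive one-sided tester that makes $\mathrm{poly}(r/\varepsilon)$ queries. The tester accesses $\mu$ only through $\mathrm{poly}(r/\varepsilon)$ samples. The polynomial does not depend on $\mathbb F$, $n$, $X$ or $\mu$.*

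The main point is the independence of $n$. Even a subtensor of side two has $2^n$ entries, and its rank $r$ decompositions have about $rn$ parameters. Our tester therefore begins by lowering the order.

Given a partition $\sigma$ of $[n]$, we can treat each block as a single coordinate. Let $\operatorname{rank}_\sigma$ and $\Delta_\sigma$ denote the rank, and the distance to rank at most $r$, of the resulting tensor. Clearly $\Delta_\sigma(f)\le\Delta(f)$. We prove a converse for a *random partition into $m$ blocks*, in which every coordinate picks its block uniformly and independently.

**Theorem 1.2 (merging theorem).** *For all positive integers $r$ and $1/\delta$ there is $m\le\mathrm{poly}(r/\delta)$ such that for every tensor $f$, and for a random partition $\sigma$ into $m$ blocks,*
$$\mathbb E_\sigma\,\Delta_\sigma(f)\le\delta\quad\Longrightarrow\quad \Delta(f)=O\big(r^{7/5}\delta^{1/5}\big).$$

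The rank in the conclusion is the same as in the hypothesis. Here and below, hidden constants are absolute.

The main tool in the proof needs three definitions.

- A *unit* is a function $G=\prod_iG_i(x_i)$ that is nowhere zero. Its *dispersion* is $|G|=\sum_i(1-\max_v\Pr[G_i=v])$.
- A *marking* is a family $H$ of subsets $H_i\subseteq X_i$. Its *weight* is $\operatorname{wt}(H)=\sum_i\mu_i(H_i)$.
- The *$H$-pattern* of $x$ is obtained by replacing every $x_i\notin H_i$ by a star. A function is *$H$-determined* if it depends only on the $H$-pattern.

**Lemma 1.3 (separation lemma).** *Let $G_1,\dots,G_k$ be units, let $\psi_1,\dots,\psi_k$ be determined by a common marking of weight at most $\Lambda_0$, and let $\delta\in(0,1]$. Then $[k]$ can be partitioned into classes so that:*

1. *$|G_j/G_{j'}|\le\Lambda_0+2k^6/\delta^2$ whenever $j,j'$ are in the same class.*
2. *The class sums $F_C=\sum_{j\in C}G_j\psi_j$ satisfy*
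$$\Pr[F_C\ne0\text{ for some class }C]\le k\cdot\Pr\Big[\sum_{j=1}^kG_j\psi_j\neq0\Big]+\delta .$$

Grouping is necessary. If $\omega$ is a primitive $k$th root of unity, then the $k$ units $\omega^{j(x_1+\dots+x_{k-1})}$ on $\{0,1\}^{k-1}$ are linearly independent, yet their sum is nonzero at only one point.

Our results concern the number of queries and not the running time. We have not optimized the exponent in Theorem 1.1, which is large. We do not address partition rank.

### Context and Motivation

Exact local-to-global statements about tensors have been studied in algebra and combinatorics. Draisma and Kuttler [DK14] showed that border rank at most $r$ is defined by equations whose degree is bounded independently of the order. Karam [Kar22] showed that, for fixed order, high rank is visible in subtensors of bounded size. Such statements allow a witness to occupy a vanishing fraction of the tensor, whereas a tester must find one at random.

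Rank at most $r$ also generalizes two classes that are known to be testable on the Boolean cube: polynomials with $r$ monomials [DLM+07] and functions with $r$ nonzero Fourier coefficients [GOS+11]. Their terms come from fixed families, while ours are arbitrary product functions. Random partitions of the coordinates have been used in testing at least since the junta tests of Fischer et al. [FKRSS04].

### Technical Contribution

In Theorem 1.2, each partition $\sigma$ supplies an approximate decomposition of $f$. These decompositions need not agree term by term (see Section 3.2). The separation lemma shows that they do agree once similar terms are grouped. This splits $f$ into pieces that can be handled one at a time, and whose ranks add up to at most $r$.

With respect to $\sigma$, each piece is a unit times a function that depends only on a few marked block values. We recover a single global unit by plurality decoding. To show that the plurality values are correct on many coordinates at once, we use an argument of Dinur, Filmus and Harsha [DFH19], based on their reverse union bound.

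After dividing by this unit, we show that the marked values of blocks can be replaced by marked values of single coordinates. A block seldom contains two of these. On inputs where no block does, any nonzero-based block factor can be rewritten as a product over coordinates, so splitting the blocks costs no rank.

### Organization

Section 2 collects basic tools. Section 3 treats rank one. We prove the merging theorem in Section 4 and deduce Theorem 1.1 in Section 5. The separation lemma is proved in Section 6.

## 2 Notation and Preliminaries

We assume that $\mu$ has full support. We write $x_B$ for the restriction of $x$ to $B\subseteq[n]$, and $\bar B$ for the complement of $B$. We let $\operatorname{Inf}_B(\varphi)$ be the probability that resampling $x_B$ changes $\varphi(x)$. Blocks of a partition are labeled and may be empty.

We often use the following fact. The probability that a random variable misses its most likely value is at most the probability that two independent copies differ.

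Call a function *$\Lambda$-sparse* if it is determined by a marking of weight at most $\Lambda$. The following properties are immediate.

- Any function of several sparse functions is sparse, with the weights added.
- A unit $U$ is $|U|$-sparse. Moreover, $|1/U|=|U|$ and $|UV|\le|U|+|V|$.
- A rank one function that is nonzero with probability at least $\delta$ is a unit times a $(1/\delta)$-sparse function. Indeed, if its factors vanish with probabilities $q_i$, then $\sum_i q_i\le\ln(1/\delta)$.

When the blocks of $\sigma$ serve as the coordinates, we speak of $\sigma$-units, of the dispersion $|U|_\sigma$, and of $(\sigma,\Lambda)$-sparse functions.

### 2.1 Boosters

A value $a\in X_i$ is a *$\theta$-booster* of an event $E$ if $\big|\Pr[E\mid x_i=a]-\Pr[E]\big|\ge\theta$. The next lemma is a weighted form of the one-dimensional reverse union bound of [DFH19].

**Lemma 2.1.** *The $\theta$-boosters of $E$ form a marking of weight at most $\Pr[E](1-\Pr[E])/\theta^2$.*

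*Proof.* The functions $\Pr[E\mid x_i]-\Pr[E]$ are projections of $1_E-\Pr[E]$ onto orthogonal subspaces. So their squared norms sum to at most the variance of $1_E$. ∎

### 2.2 Units do not cancel

Call a function *concentrated* if it takes some value with probability at least $9/10$. For a unit $U$, write $U_A=\prod_{i\in A}U_i$.

**Lemma 2.2.** *Let $A$ be a random set that contains each coordinate with probability $\rho$, and each pair of coordinates with probability at most $\rho^2$. Then for every unit $U$,*
$$\Pr_A[U_A\text{ is concentrated}]\le\frac4{\rho|U|}.$$

*Proof.* Suppose that $\Pr[U_A\ne v]\le1/10$. The $(2/5)$-boosters of this event have weight less than $1$. If $a,a'\in X_i$ are not boosters, then some setting of the other coordinates gives $U_A=v$ with both $a$ and $a'$. Hence $U_i(a)=U_i(a')$, and so $|U_A|\le1$.

The random variable $|U_A|$ has mean $\rho|U|$ and variance at most $\rho|U|$. Chebyshev's inequality gives the bound when $\rho|U|\geq 2$, and otherwise the bound is trivial. ∎

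## 3 The rank one case

### 3.1 The diamond test

We need a direct sum test over $\mathbb F^*$. The one below was proposed in [DG19], and analyzed over $\mathbb F_2$ in [WYZ25] with a constant depending on the side length. A four-query test with an absolute constant over all abelian groups appears in [BP21]. For completeness, we prove the version that we use.

**Lemma 3.1.** *Let $u\colon X\to\mathbb F^*$. Let $x,y\sim\mu$ be independent, and let $R\subseteq[n]$ be uniformly random. If*
$$\Pr\big[u(x)u(y)\ne u(x_R,y_{\bar R})\,u(y_R,x_{\bar R})\big]\le\eta,$$
*then $u$ is $O(\eta)$-close to a unit.*

*Proof.* Exchanging coordinates between $x$ and $y$ divides the pairs $(x,y)$ into orbits, and $\mu\otimes\mu$ is uniform on each orbit. On each orbit choose a most common value of $u(x)u(y)$, and call a pair *bad* if it has another value. Then $\Pr[\text{bad}]\le\eta$.

Consider the martingales $M_t=\Pr[\text{bad}\mid x_{\le t},y_{\le t}]$ and $M'_t=\Pr[\text{bad}\mid y_{\le t}]$. Write $M_t-M_{t-1}=d_t(x_t,y_t)$, suppressing the dependence on $x_{<t},y_{<t}$. Then $\sum_t\mathbb E\,d_t^2\le\eta$. For a fresh $a\sim\mu_t$, each of the six variables
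$$\mathbb E_a\,d_t(x_t,a),\qquad \mathbb E_a\,d_t(a,x_t),\tag{1}$$
$$\mathbb E_{x_{<t}}\,d_t(x_t,y_t),\qquad \mathbb E_{x_{<t}}\,d_t(y_t,x_t),\tag{2}$$
$$\mathbb E_{x_{<t},y_{<t}}\,d_t(x_t,y_t),\qquad \mathbb E_{x_{<t},y_{<t}}\,d_t(y_t,x_t)\tag{3}$$
has second moment at most $\mathbb E\,d_t^2$. Let $\tau=1/20$. By the inequalities of Chebyshev and Doob, with probability $1-O(\eta)$ these six variables, $M_t$ and $M'_t$ are at most $\tau$ for all $t$. Fix such a pair $(x,y)$.

For $w\in X_{>t}$ and $z\in X_{[n]\setminus\{t\}}$, define
$$\rho_t(w)=\frac{u(x_{\le t},w)}{u(y_{\le t},w)},\qquad D_t(z)=\frac{u(z,x_t)}{u(z,y_t)}.$$
Let $\Gamma_t$ and $\gamma_t(x_t,y_t)$ be their most likely values, with ties broken by a fixed rule. After clearing denominators, an equality between two values of $\rho_t$, or of $D_t$, says that two pairs in one orbit have the same product. So it holds unless one of the two pairs is bad. For independent random $w,w',a,z,z'$ this gives:

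- $\Pr[\rho_t(w)\ne\rho_t(w')]\le2M_t\le2\tau$. Hence $\Pr[\rho_t(w)\ne\Gamma_t]\le2\tau$.
- $\Pr[\rho_{t-1}(x_t,w)\ne\rho_{t-1}(a,w')]$ is at most $2M_{t-1}$ plus the two terms in (1). Hence $\Pr[\rho_{t-1}(x_t,w)\ne\Gamma_{t-1}]\le6\tau$.
- $\Pr[D_t(y_{<t},w)\ne D_t(z)]$ is at most $2M'_{t-1}$ plus the two terms in (2), and $\Pr[D_t(z)\ne D_t(z')]$ is at most $2M_0$ plus the two terms in (3). Hence $\Pr[D_t(y_{<t},w)\ne\gamma_t(x_t,y_t)]\le8\tau$.

Since $\rho_t(w)=\rho_{t-1}(x_t,w)\,D_t(y_{<t},w)$ and $16\tau<1$, we get $\Gamma_t=\Gamma_{t-1}\,\gamma_t(x_t,y_t)$. Now $\Gamma_0=1$ and $\Gamma_n=u(x)/u(y)$. So $u(x)=u(y)\prod_t\gamma_t(x_t,y_t)$ with probability $1-O(\eta)$, and it remains to fix $y$. ∎

### 3.2 Two examples

These examples show what changes in higher rank. They are not used in the proofs.

**Example 1: two blocks are not enough.** Lemma 3.1 only splits the coordinates in two. In contrast, the tensor $x_1+\dots+x_n$ on $\{0,1\}^n$ has rank $n$ over $\mathbb C$, although it has rank at most $2$ across every such split.

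**Example 2: terms cannot be decoded.** Give $\{0,1\}^n$ the biased measure with $\Pr[x_i=1]=1/n$. Then $x$ has fewer than $r$ ones except with probability $1/r!$. By interpolation, every rational-valued function of $\sum_ix_i$ is $(1/r!)$-close to some $\sum_{j=1}^rc_j\prod_it_j^{x_i}$. This holds for any choice of distinct nonzero rationals $t_1,\dots,t_r$. Thus two very good decompositions of the same tensor may have no term in common.

## 4 The merging theorem

A *$(\sigma,\Lambda)$-cluster* is a $\sigma$-unit times a $(\sigma,\Lambda)$-sparse function. A *random $\ell$-refinement* of a partition $\pi$ splits each block of $\pi$ into $\ell$ blocks, by giving every coordinate an independent uniform label in $[\ell]$.

**Lemma 4.1 (splitting).** *For all positive integers $r$ and $1/\delta$ there are $m_0,\Lambda\le\mathrm{poly}(r/\delta)$ such that the following holds for every $\ell$, with $\eta=16r^2\delta$. Suppose that $\mathbb E_\sigma\Delta_\sigma(f)\le\delta$ for a random partition into $m_0\ell$ blocks. Then there are a partition $\pi$, functions $f_1,\dots,f_k$ with $k\le r$, and $(\sigma,\Lambda)$-clusters $f^\sigma_1,\dots,f^\sigma_k$ for every $\ell$-refinement $\sigma$ of $\pi$, such that*
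$$\operatorname{dist}\Big(f,\sum_cf_c\Big)\le\eta,\qquad \mathbb E_\sigma\operatorname{dist}(f_c,f_c^\sigma)\le\eta\ \text{ for all }c,\qquad\sum_c\operatorname{rank}_\sigma(f_c^\sigma)\le r\ \text{ for all }\sigma .$$

**Lemma 4.2 (one cluster).** *Let $\eta\in(0,1)$, $\Lambda\ge1$, $L=\lceil\Lambda/\eta\rceil$ and $\ell=2rL^5$. Let $\sigma$ be a random $\ell$-refinement of a fixed partition $\pi$. Let $F\colon X\to\mathbb F$, and let $F^\sigma$ be $(\sigma,\Lambda)$-clusters with $\operatorname{rank}_\sigma(F^\sigma)\le r$ and $\mathbb E_\sigma\operatorname{dist}(F,F^\sigma)\le\eta$. Then there are functions $\tilde F^\sigma$ with*
$$\operatorname{rank}(\tilde F^\sigma)\le\operatorname{rank}_\sigma(F^\sigma)\qquad\text{and}\qquad\mathbb E_\sigma\operatorname{dist}(F,\tilde F^\sigma)=O(\eta^{1/5}).$$

*Proof of Theorem 1.2.* We may assume that $\eta=16r^2\delta<1$. Take $m_0,\Lambda$ from Lemma 4.1 and $\ell$ from Lemma 4.2, and set $m=m_0\ell$. Apply Lemma 4.2 to each $f_c$. The function $\sum_c\tilde f^\sigma_c$ always has rank at most $r$, and its expected distance from $f$ is $O(r\eta^{1/5})$. ∎

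Part 1 proves Lemma 4.1, and Parts 2–4 prove Lemma 4.2.

### 4.1 Part 1: splitting into clusters

Set
$$D=130r^6/\delta^2,\qquad m_0=50rD,\qquad D'=4r^2m_0/\delta,\qquad\Lambda=2rD'.$$
Label the blocks of $\sigma$ by $[m_0]\times[\ell]$, and let $\pi$ be the partition given by the first label. Given $\pi$, the partition $\sigma$ is a random $\ell$-refinement.

For every $\sigma$, choose a function closest to $f$ among sums of at most $r$ terms of $\sigma$-rank one. Make this choice in a way that ignores the labels of the blocks. Delete the terms that are nonzero with probability less than $\delta$, and call the result $T_\sigma$. Then $\mathbb E\operatorname{dist}(f,T_\sigma)\le2r\delta$. Each remaining term has the form $G_j\psi_j$, where $G_j$ is a $\sigma$-unit and $\psi_j$ is the indicator that the term is nonzero. The function $\psi_j$ is $(1/\delta)$-sparse with respect to both $\sigma$ and $\pi$.

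Call $\sigma$ *faithful* if for all terms $j,j'$ of $T_\sigma$,
$$|G_j/G_{j'}|_\pi\le2rD\quad\Longrightarrow\quad|G_j/G_{j'}|_\sigma\le D'.$$

**Claim 4.3.** *$\sigma$ is faithful with probability at least $1-\delta$.*

*Proof.* Condition on the unlabeled partition, which determines $T_\sigma$. Each block of $\pi$ is then the union of a uniformly random set of $\ell$ blocks of $\sigma$.

Let $U=G_j/G_{j'}$ satisfy $|U|_\sigma>D'$. By Lemma 2.2, the factor of $U$ on a given block of $\pi$ is concentrated with probability at most $4m_0/D'=\delta/r^2$. So except with probability $2\delta/r^2$, at least half of these factors are not concentrated. In that case $|U|_\pi\ge m_0/20>2rD$. There are at most $r^2/2$ pairs $j,j'$. ∎

Fix $\pi$ so that, over its refinements,
$$\mathbb E_\sigma\operatorname{dist}(f,T_\sigma)+\Pr_\sigma[\sigma\text{ is not faithful}]\le3r\delta .$$
Fix also one refinement $\sigma_0$ with $\operatorname{dist}(f,T_{\sigma_0})\le3r\delta$. Join two terms of $T_{\sigma_0}$ when their units satisfy $|G_j/G_{j'}|_\pi\le D$. Let $f_1,\dots,f_k$ be the sums over the connected components. Then $\sum_cf_c=T_{\sigma_0}$.

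If $\sigma$ is not faithful, set all $f_c^\sigma=0$. Otherwise, apply Lemma 1.3 to the at most $2r$ terms of $T_{\sigma_0}-T_\sigma$, using the blocks of $\pi$ as coordinates and $\Lambda_0=2r/\delta$. Within a class, ratios of units have $\pi$-dispersion at most $D$. So each class meets at most one component. Let $f^\sigma_c$ be the sum of the terms of $T_\sigma$ whose class meets component $c$. Then $\sum_c\operatorname{rank}_\sigma(f_c^\sigma)\le r$.

By the triangle inequality, two terms of $f_c^\sigma$ satisfy $|G_j/G_{j'}|_\pi\le(r+1)D$. Faithfulness gives $|G_j/G_{j'}|_\sigma\le D'$. Factoring out one of the units shows that $f_c^\sigma$ is a $(\sigma,\Lambda)$-cluster, since $rD'+r/\delta\le\Lambda$.

Finally, for faithful $\sigma$ the difference $f_c-f_c^\sigma$ is a sum of class sums. Lemma 1.3 therefore gives $\operatorname{dist}(f_c,f^\sigma_c)\le2r\operatorname{dist}(T_{\sigma_0},T_\sigma)+\delta$. Hence
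$$\mathbb E_\sigma\operatorname{dist}(f_c,f_c^\sigma)\le2r\cdot6r\delta+\delta+3r\delta\le\eta .$$
This proves Lemma 4.1. ∎

### 4.2 Part 2: decoding a global unit

We turn to Lemma 4.2. Let $\alpha=\eta^{1/5}$, which we may assume is smaller than a suitable absolute constant. We may also assume that $\Pr[F\ne0]\ge\alpha$, since otherwise $\tilde F^\sigma=0$ works.

Write $F^\sigma=G\psi$, where $G$ is a $\sigma$-unit and $\psi$ is determined by a marking of the blocks of weight at most $\Lambda$. Let $e(\sigma)=\operatorname{dist}(F,F^\sigma)$.

Independently of $\sigma$, choose a set $A$ of blocks by taking $\ell/L$ random labels inside each block of $\pi$. Let $A'$ consist of half of the chosen labels in each block of $\pi$. Let $B$ and $R$ be the unions of the blocks in $A$ and in $A'$. Then $B$ contains each coordinate independently with probability $1/L$, and $R$ is a uniformly random subset of $B$.

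Let $w_A$ be the weight of the marking on the blocks of $A$. Resampling $x_B$ changes $\psi$ with probability at most $2w_A$. Fixing the argument $x_B$ of $\psi$ in the best way gives a function $v$ with
$$\operatorname{dist}\big(F,\;G_A(x_B)\,v(x_{\bar B})\big)\le e(\sigma)+2w_A,\qquad\text{where }\ \mathbb E[e(\sigma)+2w_A]\le3\eta.\tag{4}$$

**Claim 4.4.** *There is a unit $g$, not depending on $\sigma$, such that $\varphi=F/g$ satisfies $\mathbb E_B\operatorname{Inf}_B(\varphi)=O(\alpha^2)$.*

*Proof.* Let $\eta(B,R)$ be the distance from $F$ to the functions $u_1(x_R)\,u_2(x_{B\setminus R})\,v(x_{\bar B})$ in which $u_1,u_2$ are nowhere zero. Let $\eta_B=\mathbb E_R\,\eta(B,R)$. By (4), $\mathbb E\,\eta_B\le3\eta$.

For $a,a'\in X_i$, let $\gamma_i(a,a')$ be a value $\gamma\in\mathbb F^*$ that minimizes $\Pr_z[F(a,z)\ne\gamma F(a',z)]$, where $z$ ranges over all other coordinates. We show that for every $B$,
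$$\Pr_{x,y}\Big[F(x)\ne F(y_B,x_{\bar B})\prod_{i\in B}\gamma_i(x_i,y_i)\Big]=O(\eta_B/\alpha^3).\tag{5}$$

We may assume that $\eta_B\le\alpha^3$. The best choice of $R$ gives a nowhere zero $u(x_B)$ and a function $v(x_{\bar B})$ with $\operatorname{dist}(F,uv)\le\eta_B$. In particular, $\Pr[v\ne0]\ge\alpha/2$.

For every $R$, the function $uv$ is within $\eta_B+\eta(B,R)$ of some $u_1u_2v'$. Fix the best $x_{\bar B}$ with $v(x_{\bar B})\ne0$. This shows that $u$ is within $2(\eta_B+\eta(B,R))/\alpha$ of a scalar multiple of $u_1u_2$. Such a multiple always passes the test of Lemma 3.1 for this $R$. So $u$ fails the test with probability at most $16\eta_B/\alpha$. By Lemma 3.1, there is a unit $h$ on $X_B$ for which the event $E=\{F\ne hv\}$ has probability $O(\eta_B/\alpha)$. This is at most $\alpha/20$.

By Lemma 2.1, the $(\alpha/20)$-boosters of $E$ have weight $O(\eta_B/\alpha^3)$. Let $i\in B$, and let $a,a'\in X_i$ be non-boosters. Except with probability $\alpha/5$, both $(a,z)$ and $(a',z)$ avoid $E$. So the choice $\gamma=h_i(a)/h_i(a')$ fails with probability at most $\alpha/5$. Any other choice fails whenever both points avoid $E$ and $v\ne0$, which has probability at least $3\alpha/10$. Hence $\gamma_i(a,a')=h_i(a)/h_i(a')$.

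It follows that the two sides in (5) are equal unless $x_B$ or $y_B$ contains a booster, or one of $x$ and $(y_B,x_{\bar B})$ lies in $E$. This proves (5).

Average (5) over $B$, fix the best $y$, and set $g(x)=\prod_{i=1}^n\gamma_i(x_i,y_i)$. With probability $1-O(\alpha^2)$ over $B$ and $x$ we have $\varphi(x)=F(y_B,x_{\bar B})/g_{\bar B}(x_{\bar B})$. The right-hand side does not depend on $x_B$. ∎

Call $\sigma$ *good* if $|G/g|_\sigma\le8L$.

**Claim 4.5.** *$\sigma$ is good with probability $1-O(\alpha)$.*

*Proof.* Let $U=G/g$ and $\xi=\operatorname{Inf}_B(\varphi)+2(e(\sigma)+2w_A)$, so that $\mathbb E\,\xi=O(\alpha^2)$. By (4), $\varphi$ is within $e(\sigma)+2w_A$ of a function $U_A(x_B)\,v(x_{\bar B})$. Therefore
$$\Pr[v\ne0]\ge\alpha-\xi\qquad\text{and}\qquad\Pr[v\ne0]\cdot\Pr_{x,x'}[U_A(x)\ne U_A(x')]\le\xi .$$
If $\xi\le\alpha/11$, then $U_A$ is concentrated. By Markov's inequality, this happens with probability $1-O(\alpha)$. On the other hand, if $\sigma$ is not good, then Lemma 2.2 shows that $U_A$ is concentrated with probability at most $1/2$ over $A$. ∎

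When $\sigma$ is not good we take $\tilde F^\sigma=0$. When $\sigma$ is good, let $T=F^\sigma/g$. Then $T$ has the same $\sigma$-rank as $F^\sigma$, and $\operatorname{dist}(\varphi,T)=e(\sigma)$. Moreover, $T$ is determined by a marking $(Y_b)$ of the blocks $b$ with
$$\sum_b\mu(Y_b)\le\Lambda+8L\le9L .$$

### 4.3 Part 3: from blocks to coordinates

We now replace the marking $(Y_b)$ by a marking of single coordinates. Call a real function *linear* if it is a sum of functions of one coordinate each. The next claim concerns one block.

**Claim 4.6.** *Let $Y$ be an event in a product space with $\mu(Y)\le10^{-4}$, and let $H_i=\{a:\Pr[Y\mid x_i=a]\ge1/20\}$. Then $\operatorname{wt}(H)\le1600\,\mu(Y)$. Let $P$ be the orthogonal projection onto functions that are constant outside $Y$, and let $Q$ be the orthogonal projection onto $H$-determined functions. Then every linear $h$ satisfies*
$$\|h-Qh\|^2\le4\|h-Ph\|^2.$$

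*Proof.* The weight bound is Lemma 2.1 with $\theta=1/40$. Let $\nu$ be $\mu$ conditioned on $x_i\notin H_i$ for all $i$. This is a product measure with $\nu\le2\mu$. Hence $\nu(Y)\le2\cdot10^{-4}$, and $\nu(Y\mid x_i=a)\le1/10$ for $a\notin H_i$.

Write $h=h_0+\sum_ih_i(x_i)$ with $\mathbb E_\nu h_i=0$, and let $V=\sum_i\mathbb E_\nu h_i^2$. Then $h-Qh=\sum_i1[x_i\notin H_i]\,h_i$, and so $\|h-Qh\|^2\le V$.

We have $\mathbb E_\nu(\sum_{i\ne j}h_ih_j)^2\le2V^2$. Applying Cauchy–Schwarz to the cross terms,
$$\mathbb E_\nu\Big[1_Y\Big(\sum_ih_i\Big)^2\Big]\le\frac V{10}+\sqrt{2\nu(Y)}\,V\le\frac V5 .$$
Thus $\mathbb E_\nu[1_Yh^2]\le2\nu(Y)h_0^2+2V/5\le\frac12\mathbb E_\nu h^2$. It follows that $\mathbb E_\mu[1_{\bar Y}h^2]\ge V/4$. The same holds for $h-c$ for every constant $c$, and $\|h-Ph\|^2=\min_c\mathbb E_\mu[1_{\bar Y}(h-c)^2]$. ∎

Let $\Phi(x)$ be the real standard basis vector indexed by $\varphi(x)$, and let $\Phi=\sum_S\Phi_S$ be its Efron–Stein decomposition [O'D14, Chapter 8]. Suppose that $Q$ is a conditional expectation, and that $x,x'$ are conditionally independent copies for the same conditioning. Then
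$$\Pr[\varphi(x)\ne\varphi(x')]=1-\|Q\Phi\|^2=\|\Phi-Q\Phi\|^2.\tag{6}$$
In particular, $\mathbb E_B\operatorname{Inf}_B(\varphi)=\sum_S\big(1-(1-1/L)^{|S|}\big)\|\Phi_S\|^2$. So Claim 4.4 gives
$$\sum_{|S|>L}\|\Phi_S\|^2=O(\alpha^2).\tag{7}$$
Let $I_i=\sum_{S\ni i,\,|S|\le L}\|\Phi_S\|^2$, so that $\sum_iI_i\le L$. These numbers do not depend on $\sigma$.

For good $\sigma$, call a block $b$ *light* if $\mu(Y_b)\le\tau:=\alpha/(rL)$, and *heavy* otherwise. There are at most $9rL^2/\alpha$ heavy blocks. Define a marking $H$ as follows.

- In a light block, use the marking of Claim 4.6 for $Y_b$.
- In a heavy block, take a coordinate with the largest $I_i$ and mark all its values. Leave the other coordinates unmarked.

Let $Q_H$ be the projection onto $H$-determined functions.

**Claim 4.7.** $\mathbb E_\sigma\big[1_{\sigma\text{ good}}\,\|\Phi-Q_H\Phi\|^2\big]=O(\alpha^2)$.

*Proof.* Let $P_b$ be the projection onto functions of $x_b$ that are constant outside $Y_b$. Let $Q_b$ be as in Claim 4.6 for light $b$, and the identity for heavy $b$. Put $P=\bigotimes_bP_b$ and $Q=\bigotimes_bQ_b$. Let $J$ be the set of unmarked coordinates in heavy blocks. Then $Q_H$ is the product of two commuting projections, namely $Q$ and averaging over $J$. Therefore
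$$\|\Phi-Q_H\Phi\|^2\le\|\Phi-Q\Phi\|^2+\operatorname{Inf}_J(\varphi).$$
To bound both terms, we use that two given coordinates share a block with probability at most $1/\ell$.

*The first term.* Let $N_b=Q_b+\frac34(\mathrm{Id}-Q_b)$. For linear functions $h$ on block $b$ we have
$$0\le\langle h,P_bh\rangle\le\langle h,N_bh\rangle .$$
This is Claim 4.6 for light blocks, and it is trivial for heavy ones. Inequalities between positive semidefinite forms are preserved by tensor products. The operator $\bigotimes_bN_b$ is the identity on the range of $Q$, and has norm at most $3/4$ on the orthogonal complement. Hence $\|h-Qh\|^2\le4\|h-Ph\|^2$ for every $h$ that is linear in each block.

Let $\Phi'$ be the sum of those $\Phi_S$ for which $S$ meets each block at most once. The last inequality applies to each entry of $\Phi'$, and the triangle inequality gives
$$\|\Phi-Q\Phi\|\le3\|\Phi-\Phi'\|+2\|\Phi-P\Phi\| .$$
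By (7), $\mathbb E_\sigma\|\Phi-\Phi'\|^2\le O(\alpha^2)+L^2/\ell=O(\alpha^2)$. Since $T$ is determined by $(Y_b)$, we also have $\|\Phi-P\Phi\|^2\le2e(\sigma)$.

*The second term.* Let $Z$ be the sum of $I_iI_j$ over ordered pairs $i\ne j$ that share a block. Then $\mathbb E_\sigma Z\le L^2/\ell$. In every block,
$$\Big(\sum_{i\in b}I_i-\max_{i\in b}I_i\Big)^2\le\sum_{i\ne j\in b}I_iI_j .$$
By Cauchy–Schwarz over the heavy blocks, $\sum_{i\in J}I_i\le\sqrt{9rL^2Z/\alpha}$. The expectation of the right-hand side is at most $\sqrt{9/(2\alpha L)}$, which is $O(\alpha^2)$ because $L\ge\alpha^{-5}$. Finally, (7) gives $\operatorname{Inf}_J(\varphi)\le\sum_{i\in J}I_i+O(\alpha^2)$. ∎

### 4.4 Part 4: splitting the blocks

Fix a good $\sigma$. For each $i$ with $H_i\ne X_i$, draw $z_i$ from $\mu_i$ conditioned on $z_i\notin H_i$. Let $x^z$ be obtained from $x$ by replacing every unmarked $x_i$ by $z_i$. Given the $H$-pattern of $x$, the points $x$ and $x^z$ are independent copies. By (6), we can therefore fix $z$ so that
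$$\Pr_x[\varphi(x)\ne T(x^z)]\le\|\Phi-Q_H\Phi\|^2+e(\sigma).\tag{8}$$

Write $T=\sum_j\prod_bu_{j,b}(x_b)$ with $\operatorname{rank}_\sigma(T)\le r$ terms. We turn each term of $T(x^z)$ into a function of rank at most one. In a heavy block, $u_{j,b}(x^z_b)$ already depends on a single coordinate. For the light blocks there are two cases.

- If $u_{j,b}(z_b)=0$ for some light $b$, delete term $j$. This term is nonzero only when $x_b$ contains a marked value, which has probability at most $1600\tau$. All deletions together cost $O(r\tau)=O(\alpha)$.
- Otherwise, in each light block replace $u_{j,b}(x^z_b)$ by
$$u_{j,b}(z_b)\prod_{i\in b}\frac{u_{j,b}(z_{b\setminus\{i\}},\,x^z_i)}{u_{j,b}(z_b)} .$$
The two expressions agree unless $x_b$ contains two marked values. The probability that this happens in some light block is at most $\sum_{b\text{ light}}(1600\,\mu(Y_b))^2=O(\tau L)=O(\alpha)$.

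The result $\tilde T$ has rank at most $\operatorname{rank}_\sigma(F^\sigma)$, and so does $\tilde F^\sigma=g\tilde T$. By (8) and Claims 4.5 and 4.7, $\mathbb E_\sigma\operatorname{dist}(F,\tilde F^\sigma)=O(\alpha)$. This proves Lemma 4.2. ∎

## 5 Testing tensor rank

The tester repeats the following basic test.

> **Rank test with parameters $m,s,N$.**
> 1. Choose a random partition $\sigma$ of $[n]$ into $m$ blocks.
> 2. Draw $z^1,\dots,z^s\sim\mu$. Define $f'\colon[s]^m\to\mathbb F$ by $f'(c_1,\dots,c_m)=f(x)$, where $x$ agrees with $z^{c_b}$ on the $b$th block.
> 3. Query $N$ independent uniformly random entries of $f'$.
> 4. Accept if and only if some tensor on $[s]^m$ of rank at most $r$ agrees with all the answers.

Theorem 1.2 accounts for Step 1. For the other steps we use two standard facts.

**Zero patterns [RBG01].** Over any field, $M$ polynomials of degree at most $D$ in $v$ variables have at most $\binom{MD+v}{v}\le(MD+1)^v$ zero patterns.

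**Uniform convergence** (symmetrization; see [BLM13]). Suppose that a class of $[0,1]$-valued functions has at most $\Pi$ restrictions to any $t$ points. Then for $t$ independent samples, the expected supremum of the difference between empirical and true means is at most $3\sqrt{\ln(2\Pi)/t}$.

The next lemma is in the spirit of the sampling theorems for dense constraint satisfaction [GGR98, AFKK03]. Zero patterns take the place of a bound on the alphabet size.

**Lemma 5.1.** *For all $r\geq1$ and $\beta\in(0,1)$ there is $s\le\mathrm{poly}(r/\beta)$ such that the following holds. Let $\mathcal P,\mathcal Q$ be finite probability spaces, and let $M\colon\mathcal P\times\mathcal Q\to\mathbb F$. For $w\colon\mathcal Q\to\mathbb F^r$, define*
$$c_w(p)=\min_{u\in\mathbb F^r}\Pr_q\big[M(p,q)\ne\langle u,w(q)\rangle\big].$$
*Then for independent samples $p_1,\dots,p_s$,*
$$\mathbb E\sup_w\Big(\mathbb E_p\,c_w(p)-\frac1s\sum_{l=1}^sc_w(p_l)\Big)\le\beta .$$

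*Proof.* Sample $q_1,\dots,q_t$, and define $\hat c_w(p)$ in the same way as $c_w(p)$, using only these columns. For fixed $w$ and $p$, the $t$ affine functions $u\mapsto M(p,q_l)-\langle u,w(q_l)\rangle$ have at most $(t+1)^r$ zero patterns. So for some $t\le\mathrm{poly}(r/\beta)$ we have $\mathbb E|\hat c_w(p)-c_w(p)|\le\beta/3$ for all $w,p$. It thus suffices to prove the lemma for $\hat c_w$, with bound $\beta/3$, for every fixed choice of $q_1,\dots,q_t$.

The value $\hat c_w(p)$ is determined by which subsets of the $t$ linear equations in $u$ are solvable. This in turn is determined by which minors of the $t\times(r+1)$ augmented matrix vanish. There are at most $2^{t+r+1}$ minors, each of degree at most $r$ in the $tr$ entries of $w(q_1),\dots,w(q_t)$. So the class $\{\hat c_w\}$ has at most $(sr2^{t+r+1}+1)^{tr}$ restrictions to any $s$ points. Uniform convergence completes the proof. ∎

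*Proof of Theorem 1.1.* If $f$ has rank at most $r$, then so does $f'$, and the test accepts.

Suppose that $\Delta(f)\ge\varepsilon$. Choose $\delta=\Theta(\varepsilon^5/r^7)$, with $1/\delta$ an integer, so that the bound in Theorem 1.2 is less than $\varepsilon$. For the corresponding $m$ we have $\mathbb E_\sigma\Delta_\sigma(f)>\delta$. Let $\beta=\delta/(2m+2)$, and take $s$ from Lemma 5.1.

Fix $\sigma$. The tensor $f'$ arises by replacing the $m$ blocks, one after another, by $s$ independent samples each. Consider one such step. Let $p$ be the value of the block being replaced, and let $q$ be the values of all other blocks. Before the step, the distance to rank $r$ is $\min_w\mathbb E_p\,c_w(p)$, where $w$ ranges over $r$-tuples of product functions of the other blocks. After the step, it is the minimum of the empirical means over the same $w$. By Lemma 5.1, each step lowers the expected distance by at most $\beta$. Hence $\mathbb E\,\Delta(f')\ge\delta-m\beta$.

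A tensor of rank at most $r$ on $[s]^m$ has $msr$ parameters, and its entries are polynomials of degree $m$ in them. So such tensors have at most $(Nm+1)^{msr}$ patterns of agreement with $f'$ on any $N$ entries. Let $\kappa$ be the least fraction of the $N$ queries on which such a tensor disagrees with $f'$. By uniform convergence, for some $N\le\mathrm{poly}(r/\varepsilon)$,
$$\mathbb E\,\kappa\ge\delta-(m+1)\beta=\delta/2 .$$
We always have $\kappa\le1$, and $\kappa=0$ when the test accepts. So the test rejects with probability at least $\delta/2$. Repeating it $O(1/\delta)$ times proves the theorem. ∎

## 6 The separation lemma

*Proof of Lemma 1.3.* Let $\theta=\delta/(2k^2)$ and $K=2k^5/\delta^2$.

**Choosing the classes.** Consider pairs consisting of a partition of $[k]$ into $\kappa$ classes and a marking $H$, such that:

- all $\psi_j$ are $H$-determined;
- if $j,j'$ share a class, then $G_{j,i}/G_{j',i}$ is constant outside $H_i$ for every $i$;
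- $\operatorname{wt}(H)\le\Lambda_0+(k-\kappa)K$.

The partition into singletons, with the given marking, is such a pair. Choose a pair with $\kappa$ minimal. Item 1 of the lemma then holds.

Pick one unit $G_C$ from each class. Then $F_C/G_C$ is $H$-determined. Let $v(x)=(F_C(x))_C\in\mathbb F^\kappa$. For $a,a'\in X_i\setminus H_i$, changing $x_i$ from $a$ to $a'$ multiplies $v(x)$ entrywise by the vector
$$t(i,a,a')=\big(G_{C,i}(a')/G_{C,i}(a)\big)_C .$$

**Claim 6.1.** *Let $H'$ be a marking of weight at most $K$. Let $W\subseteq\mathbb F^\kappa$ be a subspace that contains the all-ones vector $\mathbf 1$. Suppose that $W$ is closed under entrywise multiplication by $t(i,a,a')$ for all $i$ and all $a,a'\notin H_i\cup H'_i$. Then $W=\mathbb F^\kappa$.*

*Proof.* For any two classes $C\ne C'$, one of these vectors $t$ has $t_C\ne t_{C'}$. Otherwise we could merge the two classes and use the marking $H\cup H'$, contradicting the minimality of $\kappa$.

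Multiplication by $t-t_{C'}\mathbf 1$ preserves $W$, sends entry $C'$ to zero, and scales entry $C$ by a nonzero factor. Applying these operations to $\mathbf 1$ for all $C'\ne C$ shows that $W$ contains the basis vector of $C$. ∎

**Deriving new equations.** Let $\eta=\Pr[\langle\mathbf 1,v\rangle\ne0]$ and $q=\Pr[v\ne0]$. Item 2 states that $q\le k\eta+\delta$.

We show the following by induction on $d=1,\dots,\kappa$. One can fix $d-1$ coordinates and find linearly independent vectors $\lambda_1=\mathbf 1,\lambda_2,\dots,\lambda_d$ such that, over the remaining coordinates,
$$\Pr[\langle\lambda_e,v\rangle\ne0]\le\eta+(d-1)\theta\quad\text{for all }e\le d,\qquad\Pr[v\ne0]\ge q-(d-1)\theta .\tag{9}$$

The case $d=1$ is trivial. Suppose that (9) holds for some $d<\kappa$. Let $H'$ mark all values of the fixed coordinates, together with all $\theta$-boosters of the $d+1$ events in (9) in the restricted space. By Lemma 2.1,
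$$\operatorname{wt}(H')\le k+\frac{k}{4\theta^2}\le K .$$

The span of $\lambda_1,\dots,\lambda_d$ is a proper subspace. By Claim 6.1, there are $e\le d$, an unfixed coordinate $i$, and values $a,a'\notin H_i\cup H_i'$ such that the entrywise product $\lambda_{d+1}=t(i,a,a')\,\lambda_e$ lies outside this span.

Fix $x_i=a$. Since $a$ is not a booster, each probability in (9) changes by at most $\theta$. Moreover,
$$\langle\lambda_{d+1},v\rangle\big|_{x_i=a}=\langle\lambda_e,v\rangle\big|_{x_i=a'} .$$
Since $a'$ is not a booster either, this is nonzero with probability at most $\eta+d\theta$. This completes the induction.

For $d=\kappa$ the vectors $\lambda_e$ form a basis, so $v\ne0$ implies $\langle\lambda_e,v\rangle\ne0$ for some $e$. By (9), $q-k\theta\le k(\eta+k\theta)$. Hence $q\le k\eta+2k^2\theta=k\eta+\delta$. ∎
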